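\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage[centering,vscale=0.75,hscale=0.72]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{notation}[thm]{Notation}
\newtheorem{rem}[thm]{Remark}
\newtheorem{recollection}[thm]{Recollection}
\newtheorem{construction}[thm]{Construction}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\U}{\mathrm U}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\cP}{\mathcal P}
\newcommand{\cV}{\mathcal V}
\newcommand{\bK}{\mathbf K}
\DeclareMathOperator{\rdim}{rdim}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\End}{End}
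\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title{Compact connected Lie groups acting on $\R^N$ need not embed in $\mathrm O(N)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a compact connected Lie group which acts smoothly and effectively on $\R^N$ need not be isomorphic to a subgroup of $\mathrm O(N)$. For every large $N$ we find such a group, a central quotient of $\SU(p)\times\SU(p)$, with no faithful representation of dimension at most $\exp(N^{1/16})$. In the other direction, there is always a faithful representation of dimension at most $2^N$ when $N$ is large. The main step is to realize a multiple of the Adams operation $\psi^k$ of the standard representation of $\U(n)$ by an equivariant vector bundle on a contractible manifold, with rank and dimension polynomial in $n$ and independent of $k$.
\end{abstract}

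\maketitle
\tableofcontents

\section{Introduction}

Much of the theory of compact transformation groups compares smooth actions on Euclidean space with orthogonal ones. It has long been known that a smooth action need not be conjugate to an orthogonal action. The weakest form of the linearity problem forgets the action and asks only about the group:
\begin{quote}
If a compact Lie group $G$ acts smoothly and effectively on $\R^N$, is $G$ isomorphic to a subgroup of $\mathrm O(N)$?
\end{quote}
When $G$ has a fixed point, the tangent representation gives a positive answer. This covers tori and finite $p$-groups. In this paper we settle the problem for connected groups:
\begin{enumerate}\itemsep=0.15cm
\item the answer is negative, already for groups with two simple factors;
\item the dimension of the smallest faithful representation can be exponential in a power of $N$;
\item it is never more than exponential in $N$.
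\end{enumerate}

\subsection{Historical context}

Conner and Montgomery \cite{CM} constructed an action of $\mathrm{SO}(3)$ on a Euclidean space without fixed points. W.-C. and W.-Y. Hsiang \cite{HH} did the same for every nonabelian compact connected Lie group, and Oliver \cite{Ol76} obtained such actions on discs. These actions are not linearizable, but this does not prevent the group from having a faithful representation of the same dimension. The theory of geometric weight systems \cite{Hs} shows that many actions of connected groups of small dimension do resemble linear ones.

For finite groups the problem above is raised in \cite{Mu}, and its analogue for spheres in \cite{Zi} and \cite[Problem 3]{CKS}. Positive results in low dimensions are proved in \cite{GMZ,CKS}. Finite groups that act continuously on $S^N$ and do not embed in $\mathrm O(N+1)$ are constructed in \cite{Zi}, see also \cite{CKS}. For connected groups acting smoothly on $\R^N$ we know of no earlier counterexample.

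\subsection{Adams operations on contractible manifolds}

The function $g\mapsto\tr(g^k)$ on $\U(n)$ is a virtual character of degree $n$, on which the scalar $z$ acts by $z^k$. We denote it by $\psi^k$. Genuine representations with this central character can all be much larger than $n$. Our main construction shows that this difference almost disappears when the point is replaced by a contractible manifold.

\begin{thm}[see \S\ref{subsec:proofB}]\label{thm:adams}
Let $n\geq2$, and let $k\geq1$ be prime to $n!$. There exist
\begin{enumerate}\itemsep=0.15cm
\item a contractible smooth manifold $M$ without boundary, of dimension $24n^8+20n^4+2$, with a smooth action of $\U(n)$ in which the scalars act trivially;
\item a smooth equivariant complex vector bundle $\cV$ on $M$ of rank $2n^5$,
\end{enumerate}
such that, whenever $g\in\U(n)$ fixes $x\in M$, the trace of $g$ on $\cV_x$ is $2n^4\tr(g^k)$.
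\end{thm}

\subsection{Applications}

Write $\rdim G$ for the least dimension of a faithful continuous complex representation of $G$. A closed subgroup of $\mathrm O(N)$ satisfies $\rdim G\leq N$.

\begin{thm}[Corollary \ref{cor:lower} and Proposition \ref{prop:upper}]\label{thm:main}
Let $N$ be sufficiently large.
\begin{enumerate}\itemsep=0.15cm
\item There is a compact connected semisimple Lie group $G$ acting smoothly and effectively on $\R^N$ with
\[ \rdim G>\exp\big(N^{1/16}\big). \]
\item Every compact connected Lie group $G$ acting smoothly and effectively on $\R^N$ has $\rdim G\leq 2^N$.
\end{enumerate}
\end{thm}

By one-point compactification, the groups in (1) also act continuously and effectively on $S^N$.

\begin{rem}
We do not obtain smooth actions on spheres or discs, see Remark \ref{rem:discs}. We have not tried to optimize the exponent $1/16$.
\end{rem}

\subsection{Strategy}

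On a line, $\psi^k$ is the $k$-th tensor power, and $\psi^k$ is additive. We therefore build contractible $\U(a)$-spaces for all $a\leq n$ together, as a commutative monoid under direct sum, and we look for bundles that are compatible with sums. In degree $a$ the bundle is then prescribed on the decomposable points, and it has to be extended over the rest.

Both the spaces and the bundles are controlled by the space $L$ of orthogonal decompositions of $\C^a$. The fixed sets of $L$ show that new cells are needed only with very special isotropy groups (Lemma \ref{lem:fixed}). The reduced equivariant $K$-theory of $L$ vanishes in central weight $k$ (Proposition \ref{prop:Kvanishing}), and this removes the obstruction to extending the bundle.

\subsection{Related works}

Applying the Borel construction to Theorem \ref{thm:adams} gives a vector bundle on $B\U(n)$. The homotopical counterpart of the theorem is thus Sullivan's construction of unstable Adams operations \cite{Su}; see also Jackowski--McClure--Oliver \cite{JMO}. We do not use these maps. We do follow \cite{Ol76,JMO} in the way cells are attached to obtain acyclic complexes of finite dimension. Passing from equivariant complexes and bundles to smooth actions is also classical, see \cite{EL,Ol96}. We include proofs of both steps because we need bounds on dimensions.

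The space $L$ was introduced by Arone \cite{Ar} and studied by Arone and Lesh \cite{AL}. Lemma \ref{lem:fixed} and its method of proof are due to Bergner, Joachimi, Lesh, Stojanoska and Wickelgren \cite{BJLSW}. The principle that the cells of a monoid are governed by spaces of splittings is developed by Galatius, Kupers and Randal-Williams \cite{GKRW}.

\subsection*{Conventions}

Groups are compact Lie groups and subgroups are closed. A \emph{$G$-complex} is a space obtained by successively attaching countably many cells $G/K\times D^r$. We call $r$ the dimension of the cell. The \emph{cell dimension} of the complex is the supremum of the numbers $r$, and its \emph{total dimension} is the supremum of the numbers $r+\dim G/K$. A $G$-complex is $G$-homotopy equivalent to a $G$-CW complex with the same cells. For $H\subset G$, it is $H$-homotopy equivalent to an $H$-CW complex of no larger total dimension \cite{Il}.

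We write $CA$ for the cone on $A$. A \emph{bundle} is an equivariant complex vector bundle. The group of scalars of a unitary group is denoted by $S^1$. If $S^1$ acts trivially on a $\U(a)$-space, its equivariant $K$-theory \cite{Se} splits according to the weight of $S^1$ on the fibres. We write $K^*_{\U(a)}(-)_k$ for the summand of weight $k$.

\section{Preliminaries on equivariant topology}

This section contains three general constructions, in the quantitative form that we need.

\subsection{The stable range}

\begin{lem}\label{lem:stable}
Let $A$ be a $G$-complex obtained from a subcomplex $B$ by attaching cells of dimension at most $d$, and let $\cV^-,\cV^+$ be bundles on $A$. Assume that, for each $x\in A\setminus B$, every irreducible representation of $G_x$ that occurs in $\cV^-_x$ occurs at least $d$ more times in $\cV^+_x$. Then every fibrewise injective equivariant map $\cV^-|_B\to\cV^+|_B$ extends to such a map over $A$.
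\end{lem}

\begin{proof}
Over a cell $G/K\times D^r$ the two bundles are induced from representations of $K$. The space of injective $K$-maps between these is a product of spaces of injective linear maps $\C^m\to\C^{m+e}$ with $e\geq d$. It is therefore $2d$-connected, and we can extend cell by cell.
\end{proof}

\subsection{Attaching free cells}

We write $H^W_*$ for the homology of the Borel construction.

\begin{lem}\label{lem:bounded}
Let $A$ be a $W$-complex of total dimension at most $t$, and let $\kappa=\F_\ell$ (resp.\ $\kappa=\Q$). Assume that $A^S$ is $\kappa$-acyclic for every nontrivial finite $\ell$-subgroup (resp.\ nontrivial torus) $S\subset W$. Then
\[ H^H_i(CA,A;\kappa)=0\qquad\text{for all $i>t+1$ and all $H\subset W$.} \]
\end{lem}

\begin{proof}
The case of the trivial group is clear. Let $H$ be a nontrivial finite $\ell$-group (resp.\ torus), and replace $A$ by an $H$-CW complex. Let $A_s$ be the union of the subcomplexes $A^S$, where $S$ runs over the nontrivial subgroups (resp.\ subtori) of $H$. This collection is closed under finite intersections, so $A_s$ is $\kappa$-acyclic by Mayer--Vietoris. Outside $A_s$ the isotropy groups are trivial (resp.\ finite). Hence
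\[ H_i^H(CA,A;\kappa)\simeq H^H_{i-1}(A,A_s;\kappa)\simeq H_{i-1}(A/H,A_s/H;\kappa), \]
which vanishes for $i>t+1$.

For general $H$, let $T$ be a maximal torus. If $H'\subset H$ and $\chi(H/H')$ is invertible in $\kappa$, the transfer \cite{BG} shows that $H_*^{H'}\to H_*^H$ is onto. For $\kappa=\Q$ we take $H'=T$. For $\kappa=\F_\ell$ we take the preimage $H'$ in $N_H(T)$ of a Sylow $\ell$-subgroup of $N_H(T)/T$. This group contains an increasing sequence of finite $\ell$-groups $S_j$ which surject onto $H'/T$ and exhaust the $\ell$-power torsion of $T$. The reduced mod $\ell$ homology of the tori $H'/S_j$ vanishes in the colimit. So $H_*^{H'}$ is the colimit of the $H_*^{S_j}$, and we conclude by the first case.
\end{proof}

\begin{prop}\label{prop:filling}
Let $A$ be a $W$-complex of total dimension at most $t$, where $t\geq1$.
\begin{enumerate}\itemsep=0.15cm
\item If the hypothesis of Lemma \ref{lem:bounded} holds for $\F_\ell$, then $A$ can be made $\F_\ell$-acyclic by attaching free cells $W\times D^r$ with $r\leq t+3$.
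\item If $W$ is connected and the hypothesis holds for $\Q$ and for every $\F_\ell$, then $A$ can be made contractible in the same way.
\end{enumerate}
In both cases the new cells of each dimension are attached simultaneously.
\end{prop}

\begin{proof}
Put $m=t+1$. Attach free cells of dimension at most $m$ to obtain an $(m-1)$-connected complex $A'$. Let $H\subset W$ be an open subgroup and let $\kappa$ be one of the fields in the hypothesis. The groups $H^H_i(A',A;\kappa)$ vanish for $i>m$. By Lemma \ref{lem:bounded} and the connectivity of $A'$,
\begin{equation}\label{eq:concentrated}
H_i^H(CA',A';\kappa)=0\qquad\text{for } i\neq m+1.
\end{equation}
Since $BW^\circ$ is simply connected, $H^{W^\circ}_{m+1}(CA',A')\simeq H_m(A')$ with any coefficients.

(1) Put $\Pi=H_m(A';\F_\ell)$. Apply \eqref{eq:concentrated} to $W^\circ$ and to the preimage of a Sylow $\ell$-subgroup $S$ of $\pi_0W$. This gives $H_j(S;\Pi)=0$ for $j>0$. So $\Pi$ is free over $\F_\ell[S]$, and hence projective over $\F_\ell[\pi_0W]$.

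Attach countably many further free $m$-cells trivially. This adds to $\Pi$ a free module of infinite rank, so $\Pi$ becomes free by the Eilenberg swindle. By the Hurewicz theorem a basis of $\Pi$ is represented by spheres, and we attach free $(m+1)$-cells along them. The resulting complex $A''$ has $H_*^{W^\circ}(CA'',A'';\F_\ell)=0$. The lowest nonzero reduced homology group of $A''$ would survive in the Serre spectral sequence, so $A''$ is $\F_\ell$-acyclic.

(2) By \eqref{eq:concentrated} for all prime fields, $H^W_*(CA',A';\Z)$ is concentrated in degree $m+1$, where it equals $\pi_m(A')$. Choose a free resolution $0\to F_1\to F_0\to\pi_m(A')\to0$. Attach free $(m+1)$-cells along a basis of $F_0$. The new complex $A''$ is $m$-connected, and $H^W_*(CA'',A'';\Z)$ is concentrated in degree $m+2$, where it equals $F_1\simeq\pi_{m+1}(A'')$. Attaching free $(m+2)$-cells along a basis of $F_1$ gives a simply connected acyclic complex.
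\end{proof}

\subsection{Thickening}

\begin{prop}\label{prop:thickening}
Let $Y$ be a contractible $G$-complex of cell dimension at most $d$, with a bundle $\cV$. Let $U$ be an orthogonal representation such that every isotropy group of $Y$ is the stabilizer of a vector of $U$. Put $U'=U^{\oplus(d+1)}\oplus\R^{2d+1}$.

Then there is a contractible smooth $G$-manifold $M$ with a smooth bundle $\cV_M$, with the following property. The manifold $M$ is an increasing union of invariant open sets, each equivariantly diffeomorphic to an open subset of $U'\oplus U'$, and on each of them $\cV_M$ is the pullback of $\cV$ along a $G$-map to $Y$.
\end{prop}

\begin{proof}
We may assume that $Y$ is a $G$-CW complex, and write it as an increasing union of finite subcomplexes $Y_j$.

Each $Y_j$ embeds in $U'$. Indeed, for $0\leq r\leq d$ define $f_r$ on the $r$-skeleton as follows. It is zero on the $(r-1)$-skeleton, and on a cell $G/K\times D^r$ it is $(gK,v)\mapsto(1-|v|)\,gu$, where $u\in U$ has stabilizer $K$. Extend $f_r$ to a $G$-map $Y_j\to U$. Then $(f_0,\dots,f_d)$ is injective on each orbit. Together with an embedding of $Y_j/G$ in $\R^{2d+1}$, it gives an embedding of $Y_j$.

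A finite $G$-CW complex is a $G$-ENR \cite[\S5.2]{tD}. So there is an invariant open neighbourhood $M_j\subset U'$ of $Y_j$ with a $G$-retraction $M_j\to Y_j$. Choose a smooth $G$-map $e_j\colon M_j\to M_{j+1}$ which is $G$-homotopic to $M_j\to Y_j\subset Y_{j+1}\subset M_{j+1}$. For a small enough smooth invariant function $\varepsilon_j>0$ on $M_j$, the map
\[ \Phi_j\colon M_j\times U'\longrightarrow M_{j+1}\times U',\qquad (x,v)\longmapsto\Big(e_j(x)+\frac{\varepsilon_j(x)\,v}{\sqrt{1+|v|^2}},\ x\Big) \]
is an equivariant open embedding. Let $M$ be the union of the $M_j\times U'$ along these maps.

Each $Y_j$ is null-homotopic in some $Y_{j'}$, so all homotopy groups of $M$ vanish. Give the pullback of $\cV$ to $M_j\times U'$ a smooth structure. By homotopy invariance these bundles are compatible with the $\Phi_j$ up to smooth isomorphism, so they glue to a bundle $\cV_M$.
\end{proof}

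\section{Orthogonal decompositions}

From here to the end of \S\ref{sec:bundles} we fix $n\geq2$ and an integer $k\geq1$ prime to $n!$. In this section $V$ is a Hermitian space of dimension $a$ with $1\leq a\leq n$, and $G=\U(V)$.

\subsection{Traceless subgroups}

\begin{defin}
Let $S^1\subset Q\subset G$ and put $\overline Q=Q/S^1$. We say that $Q$ is \emph{$\ell$-primary} if $\overline Q$ is a finite $\ell$-group, and \emph{primary} if this holds for some prime $\ell$. A primary subgroup is \emph{traceless} if $\overline Q$ is elementary abelian and $\tr(g)=0$ for all $g\in Q\setminus S^1$. We write $\cP(V)$ for the set of traceless subgroups.
\end{defin}

The set $\cP(V)$ contains $S^1$. It is stable under conjugation and under passage to subgroups containing $S^1$.

\begin{lem}\label{lem:traceless}
Let $Q\in\cP(V)$.
\begin{enumerate}\itemsep=0.15cm
\item We have $|\overline Q|\leq a^2$. In particular $\cP(V)$ consists of finitely many conjugacy classes.
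\item Every irreducible representation of $Q$ of central weight $k$ has multiplicity at least $1$ in $\psi^k|_Q$.
\item The group $Q$ is the stabilizer in $G$ of a pair of elements of $\End(\End V)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Representatives of distinct elements of $\overline Q$ are orthogonal in $\End V$. A compact Lie group has finitely many conjugacy classes of subgroups of a given finite order.

(2) Let $g\in Q\setminus S^1$. Then $g^\ell$ is scalar and $\tr(g^j)=0$ for $0<j<\ell$. So $g$ has $\ell$ eigenvalues of equal multiplicity, and $\ell$ divides $a$. Thus $\ell\nmid k$ and $\tr(g^k)=0$. The multiplicity of an irreducible representation $\pi$ of central weight $k$ is therefore $a\dim\pi/|\overline Q|$. This number is positive, and it is an integer because $\psi^k$ is a virtual character.

(3) Decompose $\End V=\bigoplus_\chi(\End V)_\chi$ under the characters of $\overline Q$. The $Q$-modules $V$ and $V\otimes\chi$ have the same character, so each $(\End V)_\chi$ contains an invertible element. The algebra $\prod_\chi\End((\End V)_\chi)$ is fixed by $Q$ and, being semisimple, is generated by two elements. If $g\in G$ fixes these, then $\Ad g$ acts on $(\End V)_\chi$ by a scalar $s(\chi)$. Multiplying invertible elements gives $s(\chi\chi')=s(\chi)s(\chi')$. Hence $s$ is evaluation at some $q\in Q$. Then $\Ad g=\Ad q$, and $g\in Q$.
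\end{proof}

\subsection{Fixed points}

\begin{notation}
A \emph{decomposition} of $V$ is an unordered set of nonzero, mutually orthogonal subspaces with sum $V$, called its \emph{parts}. It is \emph{proper} if it has at least two parts. We write $\lambda\leq\lambda'$ if $\lambda$ refines $\lambda'$. Let $L=L(V)$ be the realization of the topological poset of proper decompositions. It is a finite $G$-CW complex, whose $s$-cells are given by the space $L_s$ of chains $\lambda_0<\dots<\lambda_s$. Every isotropy group of $L$ contains a maximal torus of $G$.

If the projections onto the parts of $\lambda$ commute with those of $\nu$, we write $\lambda\wedge\nu$ for the common refinement.
\end{notation}

Ranks of projections are locally constant, so the maps of posets used below are continuous. Two such maps $f\leq f'$ induce homotopic maps of realizations.

\begin{lem}[{cf.\ \cite{BJLSW}}]\label{lem:fixed}
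Let $a\geq2$, and let $Q$ be primary. If $Q$ is not traceless, then $L^Q$ is contractible. If $Q$ is traceless, then $L^Q$ is nonempty.
\end{lem}

\begin{proof}
We may assume that $\overline Q$ is a nontrivial $\ell$-group. Let $z\in Q$ have image central of order $\ell$ in $\overline Q$. The eigenspaces of $z$ form a proper decomposition $\nu$ fixed by $Q$. This proves the second assertion.

Suppose that $Q$ is not traceless. We can then choose $z$ so that it does not permute transitively the parts of any proper $Q$-fixed decomposition. If $\overline Q$ is elementary abelian, take a nonscalar $z$ of nonzero trace. Otherwise the Frattini subgroup of $\overline Q$ is nontrivial, so it meets the centre, and we take the image of $z$ in this intersection. If $z$ were transitive there would be $\ell$ parts. The group $\overline Q$ would permute them through a group of order $\ell$, in which the Frattini subgroup has trivial image. This is a contradiction.

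For a proper $Q$-fixed decomposition $\lambda$, let $\lambda/z$ be obtained by adding up the parts in each $z$-orbit. It is again proper and $Q$-fixed, and its parts are $z$-stable. The inequalities
\[ \lambda\ \leq\ \lambda/z\ \geq\ (\lambda/z)\wedge\nu\ \leq\ \nu \]
contract $L^Q$.
\end{proof}

\subsection{A computation in equivariant $K$-theory}

\begin{recollection}[Highest weights]\label{rec:highest}
Let $K\subset G$ contain a maximal torus of $G$. We identify weights and cocharacters by the trace form. Let $\pi$ be an irreducible representation of $K$. Its weights of maximal length form a single $K$-conjugacy class of cocharacters $\mu\colon S^1\to K$. The $\mu$-weight space is an irreducible representation $\pi^\mu$ of the centralizer $K_\mu$, on which a maximal torus acts through $\mu$. The map $\pi\mapsto(\mu,\pi^\mu)$ is a bijection onto the $K$-conjugacy classes of such pairs. This is the Cartan--Weyl theorem for disconnected groups \cite[Theorem 1.17]{Vo}, combined with Clifford theory.
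\end{recollection}

\begin{prop}\label{prop:Kvanishing}
If $a\geq2$, then $K_G^*(CL,L)_k=0$.
\end{prop}

\begin{proof}
Take $V=\C^a$ with diagonal torus $T$, and let $L_{-1}$ be a point. Each $L_s$ is a finite union of orbits, so it has no odd $K$-theory. By the skeletal spectral sequence, it suffices to show that the complex
\[ C^s=K^0_G(L_s)_k,\qquad s\geq-1, \]
is exact. For an integer $\rho$, let $F_\rho C^s$ be generated by the bundles whose weights $\nu\in\Z^a$ at all $T$-fixed points satisfy $|\nu|^2\leq\rho$. These are subcomplexes with union $C^\bullet$, and $F_{-1}=0$. We show that each $F_\rho/F_{\rho-1}$ is exact.

Let $\mu=(\mu_1\geq\dots\geq\mu_a)\in\Z^a$ satisfy $|\mu|^2=\rho$ and $\sum\mu_i=k$. View $\mu$ as a circle in $G$, and let $Z$ be its centralizer. The group $Z$ is a product of unitary groups, and the weight $\mu$ extends to a character $\chi_\mu$ of $Z$. For a finite union $O$ of $Z$-orbits, let $N(O)$ be the Grothendieck group of those bundles on $O$ on whose fibres the identity components of the stabilizers act trivially. This is a Bredon coefficient system for $Z$.

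Let $\cV$ be a bundle on $L_s$ whose weights satisfy the bound defining $F_\rho$. Over the fixed set $L_s^\mu$, let $\cV^\mu$ be the $Z$-subbundle on which the circle $\mu$ has weight $\rho$. Every $Z$-orbit in $L_s^\mu$ contains a $T$-fixed point. A weight $\nu$ of $\cV^\mu$ at such a point satisfies $\langle\nu,\mu\rangle=|\mu|^2\geq|\nu|^2$, so $\nu=\mu$. Hence $\cV^\mu\otimes\chi_\mu^{-1}$ defines an element of $N(L_s^\mu)$, which is zero if $\cV$ lies in $F_{\rho-1}$. We obtain a map of complexes
\[ F_\rho C^\bullet/F_{\rho-1}C^\bullet\longrightarrow\bigoplus_\mu N(L_\bullet^\mu). \]

For an orbit $G/K$, the $Z$-orbits in $(G/K)^\mu$ correspond to the $K$-conjugacy classes of cocharacters of $K$ that are conjugate to $\mu$ in $G$. Their stabilizers are the centralizers in $K$ of these cocharacters. So by Recollection \ref{rec:highest} our map takes a basis bijectively to a basis.

The complex $N(L^\mu_\bullet)$ computes the reduced Bredon cohomology of the $Z$-complex $L^\mu$. Since $a\nmid k$, the cocharacter $\mu$ is not scalar, and its eigenspaces form a proper $Z$-fixed decomposition $\nu_\mu$. The inequalities $\lambda\geq\lambda\wedge\nu_\mu\leq\nu_\mu$ contract $L^\mu$ equivariantly for $Z$. So this complex is exact.
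\end{proof}

\begin{notation}
For a pair $(A,B)$ of $G$-complexes on which $S^1$ acts trivially, let $\bK^*(A,B)$ be the pro-group $\{K_G^*(A',B')_k\}$ indexed by the finite subpairs. This is a homotopy invariant cohomology theory with values in pro-groups, see \cite{AHJM}.

Let $P$ be a $G$-complex with traceless isotropy groups such that $P^Q$ is contractible for every $Q\in\cP(V)$. It is a universal space for the family of all subgroups of traceless subgroups.
\end{notation}

\begin{cor}\label{cor:prozero}
If $a\geq2$, then $\bK^*(P\times CL,P\times L)=0$.
\end{cor}

\begin{proof}
We use the completion theorem of Adams, Haeberly, Jackowski and May \cite{AHJM}. For a family $\mathcal F$ and a finite $G$-CW pair $(A,B)$, it says that pullback identifies the $K_G$-theory pro-group of $E\mathcal F\times(A,B)$ with $\{K_G^*(A,B)/J K_G^*(A,B)\}$. Here $J$ runs over the finite products of kernels of the restrictions $R(G)\to R(H)$, $H\in\mathcal F$. In particular the pullback from $K_G^*(A,B)$ is an epimorphism of pro-groups. It preserves central weights, so Proposition \ref{prop:Kvanishing} gives the result.
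\end{proof}

\section{Cellular monoids}

We construct two monoids. The first has contractible fixed sets for all primary subgroups, and it will carry the bundles. The second has polynomially bounded dimension, and it maps to a finite part of the first.

\subsection{Definitions}

Consider sequences $X=(X_a)_{a\geq0}$, where $X_a$ is a $\U(a)$-space. For a Hermitian space $V$ of dimension $a$, let $X(V)$ be the $\U(V)$-space obtained from $X_a$ by transport of structure. Sequences form a symmetric monoidal category under
\[ (X\otimes X')_a=\coprod_{b+c=a}\U(a)\times_{\U(b)\times\U(c)}(X_b\times X'_c). \]
A commutative monoid thus has associative and commutative sum maps $X(V)\times X(V')\to X(V\oplus V')$.

\begin{construction}\label{con:cells}
A \emph{generating cell} of degree $a$, with $1\leq a\leq n$, is a space $\U(a)/Q\times D^r$ with $Q$ traceless, placed in degree $a$. To attach it to a commutative monoid is to form a pushout along the map of free commutative monoids
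\[ \Sym(\U(a)/Q\times S^{r-1})\longrightarrow\Sym(\U(a)/Q\times D^r). \]
A \emph{cellular monoid} is obtained from the unit monoid, a point in degree $0$, by successively attaching countably many generating cells. It is \emph{finite} if there are finitely many.

Filtering each pushout by the number of occurrences of the new cell gives the following description of $X_a$. For every monomial $e_1\cdots e_s$ of degree $a$ in the generating cells $e_i=\U(a_i)/Q_i\times D^{r_i}$, there is one \emph{block}
\begin{equation}\label{eq:block}
\U(a)\times_{(Q_1\times\dots\times Q_s)\rtimes\Sigma}(D^{r_1}\times\dots\times D^{r_s}),
\end{equation}
where $\Sigma$ is the group of permutations of equal factors. Each block is attached along its boundary to earlier blocks. Triangulating the product of discs equivariantly for $\Sigma$ divides the block into cells of dimension at most $\sum r_i$. So $X_a$ is a $\U(a)$-complex, on which $S^1$ acts trivially.

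We write $\partial X_a$ for the subcomplex formed by the blocks with $s\geq2$. It depends only on the generating cells of degree less than $a$.
\end{construction}

Two consequences of this description will be used throughout. First, every $x\in X(V)$ is uniquely a sum of points $x_i\in X(V_i)\setminus\partial X(V_i)$, for a decomposition $V=\bigoplus V_i$, and each $x_i$ has a traceless stabilizer. We call the $x_i$ the \emph{summands} of $x$. Second, every compact subset of $X_a$ lies in a finite cellular submonoid, and any two finite cellular submonoids lie in a third.

\begin{lem}\label{lem:stabilizers}
Let $X$ be a cellular monoid and $V=\C^n$. Every isotropy group of $X_n$ is the stabilizer of a vector of $\End(\End V)^{\oplus3}$.
\end{lem}

\begin{proof}
Let $x$ have summands $x_i\in X(V_i)$, and let $p_i\in\End V$ be the projection onto $V_i$. Write $i\sim j$ if some isometry $V_i\to V_j$ takes $x_i$ to $x_j$. Choose nonzero scalars $c_i$ such that $c_i=c_j$ exactly when $i\sim j$. Let $u_0\in\End(\End V)$ send $p_i$ to $c_ip_i$ and vanish on the orthogonal complement of the $p_i$.

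By Lemma \ref{lem:traceless}(3), choose a pair in $\End(\End V_i)$ with the same stabilizer as $x_i$. Make this choice once in each equivalence class, and transport it to the other members. Extending by zero and adding over $i$, we get $u_1,u_2\in\End(\End V)$.

The stabilizer of $x$ fixes $(u_0,u_1,u_2)$. Conversely, suppose that $g$ fixes this triple. Then $\Ad g$ preserves the algebra spanned by the $p_i$ in each equivalence class, so it permutes these $p_i$. After multiplying $g$ by an element that fixes $x$, we may assume that $g$ preserves each $V_i$. It then fixes each chosen pair, and hence each $x_i$.
\end{proof}

\subsection{The decomposable points}

\begin{prop}\label{prop:comparison}
Let $X$ be a cellular monoid and $2\leq a\leq n$. There is a $\U(a)$-complex $B$ with equivariant maps
\[ \partial X_a\xleftarrow{\ \alpha\ }B\xrightarrow{\ \beta\ }L(\C^a) \]
such that:
\begin{enumerate}\itemsep=0.15cm
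\item $\alpha$ is an equivariant homotopy equivalence;
\item if $X_b^{Q'}$ is contractible (resp.\ $\F_\ell$-acyclic) for all $1\leq b<a$ and all $\ell$-primary $Q'$, then $\beta^Q$ is a weak equivalence (resp.\ an $\F_\ell$-homology equivalence) for all $\ell$-primary $Q$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $B_s$ be the space of chains $\lambda_0<\dots<\lambda_s$ in $L_s$ together with a point of $X(V')$ for each part $V'$ of $\lambda_0$. The sum maps make $B_\bullet$ a semi-simplicial space. Let $B$ be its realization. The map $\alpha$ adds up the points, and $\beta$ forgets them.

(1) A point of $X_a$ is a sum along $\lambda$ exactly when the decomposition given by its summands refines $\lambda$, and it is then a sum in only one way. Let $\Pi_s$ be the nerve of the poset of partitions of $\{1,\dots,s\}$ into at least two subsets. It follows that $B$ is built in the same way as $\partial X_a$, with the product of discs in each block \eqref{eq:block} multiplied by $\Pi_s$. When $X$ is finite this identification is a continuous bijection of compact Hausdorff spaces, and the general case follows by passing to the union. For $s\geq2$ the poset has a least element, so $\Pi_s$ is equivariantly contractible. We conclude by the gluing lemma.

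(2) The map $B_s^Q\to L_s^Q$ is a fibre bundle over each component. Its fibres are products of spaces $X(V')^{Q'}$, with one factor for each $Q$-orbit of parts $V'$ of $\lambda_0$. Here $Q'\subset\U(V')$ is the image of the stabilizer of $V'$ in $Q$, which is $\ell$-primary. So $B_s^Q\to L_s^Q$ is an equivalence of the required kind for every $s$, and the same holds for the realizations.
\end{proof}

\subsection{A large monoid and a small one}

\begin{prop}\label{prop:large}
There is a cellular monoid $E$, with $E_1$ a point, such that $E_a^Q$ is contractible for all $1\leq a\leq n$ and all primary $Q$.
\end{prop}

\begin{proof}
Start with one $0$-cell in degree $1$. Suppose that the cells of degree less than $a$ have been attached. By Proposition \ref{prop:comparison} and Lemma \ref{lem:fixed}, $(\partial E_a)^Q$ is contractible for every primary $Q$ that is not traceless. Generating cells of degree $a$ have no points fixed by such a $Q$.

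Now take the conjugacy classes of traceless subgroups $Q$ in order of decreasing $|\overline Q|$. For each of them, attach cells $\U(a)/Q\times D^r$ until the fixed set of $Q$ is contractible. This does not change the fixed sets of the groups already treated.
\end{proof}

\begin{prop}\label{prop:small}
There is a cellular monoid $Y$ such that $Y_a$ is contractible and has cell dimension at most $2a^4$, for all $1\leq a\leq n$. It is built in finitely many steps, each of which attaches a set of generating cells of one degree simultaneously.
\end{prop}

\begin{proof}
Let $Y_1$ be a point. Let $a\geq2$, and suppose that the cells of degree less than $a$ have been attached. By Smith theory, $Y_b^{Q'}$ is $\F_\ell$-acyclic for $b<a$ and $Q'$ $\ell$-primary. Proposition \ref{prop:comparison} and Lemma \ref{lem:fixed} show that $(\partial Y_a)^Q$ is $\F_\ell$-acyclic for every $\ell$-primary $Q$ that is not traceless.

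Let $S\supsetneq S^1$ be a torus, with weight spaces $V_1,\dots,V_s$. If $S$ fixes a point, it acts by scalars on the subspace of each summand, because the stabilizer of a summand has identity component $S^1$. Hence $(\partial Y_a)^S=\prod_iY(V_i)$, which is contractible. None of the fixed sets considered so far is changed by generating cells of degree $a$.

We treat the conjugacy classes of traceless subgroups $Q$ in order of decreasing rank of $\overline Q$. Let $A$ be the complex constructed so far in degree $a$. Suppose first that $\overline Q$ is a nontrivial $\ell$-group, and put $W=N_{\U(a)}(Q)/Q$. The preimage of a nontrivial finite $\ell$-subgroup of $W$ is $\ell$-primary, and either it is not traceless or it has been treated already. So Proposition \ref{prop:filling}(1) applies to the $W$-complex $A^Q$. A free $W$-cell attached to $A^Q$ is the same as a cell $\U(a)/Q\times D^r$ attached to $A$. We can thus make $A^Q$ $\F_\ell$-acyclic. This does not change the fixed sets of the other conjugacy classes of the same or higher rank.

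In the last step $Q=S^1$. Then Proposition \ref{prop:filling}(2), applied to $\U(a)/S^1$, makes $A$ contractible.

It remains to bound the dimension. The complex $\partial Y_a$ has cell dimension at most $2(a-1)^4+2$. Total dimension exceeds cell dimension by at most $a^2$, so the treatment of each rank raises the cell dimension by at most $a^2+3$. By Lemma \ref{lem:traceless}(1) there are at most $2\log_2a+1\leq2a$ ranks. Finally,
\[ 2a^4-\big(2(a-1)^4+2+2a(a^2+3)\big)=2(a-2)(3a^2+1)\geq0.\qedhere \]
\end{proof}

\begin{lem}\label{lem:map}
There is a map of monoids from $Y$ to a finite cellular submonoid of $E$.
\end{lem}

\begin{proof}
Suppose that the map has been defined after some of the steps, with values in a finite submonoid $F$, and that the next step attaches cells of degree $a$. For $Q$ traceless, $F_a^Q$ is a compact subset of the contractible space $E_a^Q$. There are finitely many such $Q$ up to conjugacy. So there is a finite submonoid $F'\supset F$ such that each $(F'_a)^Q$ is nonempty and each inclusion $F_a^Q\to(F'_a)^Q$ is null-homotopic. The map then extends over all the new cells, with values in $F'$.
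\end{proof}

\section{Adams bundles}\label{sec:bundles}

We first construct bundles of large rank on the finite submonoids of $E$. We then pull them back to $Y_n$, where the rank can be lowered.

\subsection{Additive bundles}

\begin{defin}
A bundle $\cV$ on a $\U(a)$-space has \emph{type $c$} if every $g$ that fixes a point $x$ has trace $c\tr(g^k)$ on $\cV_x$.

Let $F$ be a finite cellular monoid. An \emph{additive bundle of type $c$ up to degree $m$} consists of bundles $\cV_a$ of type $c$ on $F_a$, for $1\leq a\leq m$, together with isomorphisms
\[ (\cV_a)_x\oplus(\cV_b)_y\simeq(\cV_{a+b})_{x\oplus y}\qquad(a+b\leq m). \]
These are required to be continuous, equivariant, associative and commutative.
\end{defin}

\begin{lem}\label{lem:gluing}
Let $2\leq a\leq n$. An additive bundle of type $c$ up to degree $a-1$ determines a bundle $\partial\cV$ of type $c$ on $\partial F_a$. Any extension of $\partial\cV$ to a bundle of type $c$ on $F_a$ gives an additive bundle up to degree $a$.
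\end{lem}

\begin{proof}
The fibre of $\partial\cV$ at $x$ is the direct sum of the given fibres at the summands of $x$. On each block \eqref{eq:block} with $s\geq2$, take the bundle induced from the direct sum of the given bundles on the discs. Over the boundary of the block, additivity identifies this bundle with the pullback of the one constructed on the earlier blocks. Continuity of this identification can be checked after pullback to products of blocks of the $F_{a_i}$, where it follows from the continuity of the given isomorphisms. Clutching defines $\partial\cV$, and the additivity isomorphisms in degree $a$ hold by construction.

Suppose that $g$ fixes $x$. It permutes the subspaces $V_i$ of the summands, and its trace on the fibre is $\sum c\tr(g^k|V_i)$, summed over those $V_i$ that $g$ preserves. Since $k$ is prime to $n!$, these are also the $V_i$ that $g^k$ preserves. So the sum equals $c\tr(g^k)$.
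\end{proof}

\begin{lem}\label{lem:prozeroE}
For $2\leq a\leq n$ we have $\bK^*(E_a,\partial E_a)=0$.
\end{lem}

\begin{proof}
The points outside $\partial E_a$ have traceless stabilizers. So the projection
\[ (P\times E_a,P\times\partial E_a)\longrightarrow(E_a,\partial E_a) \]
induces an equivariant homotopy equivalence of quotient spaces. By Proposition \ref{prop:large}, the projection $P\times E_a\to P$ is an equivariant homotopy equivalence. By Proposition \ref{prop:comparison}, so are the maps $P\times\partial E_a\leftarrow P\times B\to P\times L$, and these are maps over $P$. Each of these claims is checked on fixed sets. Therefore $\bK^*(E_a,\partial E_a)\simeq\bK^*(P\times CL,P\times L)$, which is zero by Corollary \ref{cor:prozero}.
\end{proof}

\begin{prop}\label{prop:bundles}
Let $1\leq a\leq n$. Every finite cellular submonoid $F\subset E$ carries an additive bundle of type $c$ up to degree $a$, for all sufficiently large $c$.
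\end{prop}

\begin{proof}
For $a=1$, take $c$ copies of the character $z\mapsto z^k$. Let $a\geq2$, put $G=\U(a)$, and assume the statement for $a-1$ and all finite submonoids.

For $Q$ traceless, $E_a^Q$ is connected, and $(\partial E_a)^Q$ is nonempty by Lemma \ref{lem:fixed} and Proposition \ref{prop:comparison}. So we can choose a finite submonoid $F'\supset F$ such that, for each traceless $Q$, every point of $F_a^Q$ is joined to $(\partial F'_a)^Q$ by a path in $(F'_a)^Q$. By Lemma \ref{lem:prozeroE}, there is a finite submonoid $F''\supset F'$ such that the restriction
\[ K^1_G(F''_a,\partial F''_a)_k\longrightarrow K^1_G(F'_a,\partial F'_a)_k \]
is zero.

Let $c$ be at least the cell dimension of $F_a$, and so large that $F''$ carries an additive bundle of type $c$ up to degree $a-1$. Lemma \ref{lem:gluing} gives a bundle $\partial\cV$ on $\partial F''_a$, of central weight $k$. By naturality of the connecting homomorphism, the class of its restriction to $\partial F'_a$ extends to a class $\xi\in K_G^0(F'_a)_k$.

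Let $x\in F_a\setminus\partial F_a$, with stabilizer $Q$. The fibre of $\xi$ in $R(Q)$ is constant along paths in $(F'_a)^Q$. Hence
\begin{equation}\label{eq:fibre}
\xi_x=c\,\psi^k|_Q.
\end{equation}

Write $\xi|_{F_a}=[\cV^+]-[\cV^-]$, with bundles of central weight $k$. After adding one representation of central weight $k$ to both, there is an isomorphism $\partial\cV\oplus\cV^-\simeq\cV^+$ over $\partial F_a$. By \eqref{eq:fibre} and Lemma \ref{lem:traceless}(2), every irreducible constituent of $\cV_x^-$ occurs at least $c$ more times in $\cV_x^+$, for all $x\in F_a\setminus\partial F_a$. So Lemma \ref{lem:stable} extends the injection $\cV^-\to\cV^+$ from $\partial F_a$ to $F_a$. Its cokernel extends $\partial\cV|_{\partial F_a}$, and it has type $c$ by \eqref{eq:fibre}. We conclude by Lemma \ref{lem:gluing}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:adams}}\label{subsec:proofB}

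Put $d=2n^4$. By Proposition \ref{prop:small}, the complex $Y_n$ is contractible and has cell dimension at most $d$. By Lemma \ref{lem:map} and Proposition \ref{prop:bundles}, for some $c\geq1$ it carries a bundle $\cV'$ of type $c$ and a bundle $\cV''$ of type $c+1$.

At any point, an irreducible constituent of the fibre of $\cV'$ has positive multiplicity in $\psi^k$, so it occurs at least once more in the fibre of $\cV''$. Lemma \ref{lem:stable}, with $B=\emptyset$, gives an injection $(\cV')^{\oplus d}\to(\cV'')^{\oplus d}$. Its cokernel is a bundle of type $d$ on $Y_n$, of rank $dn=2n^5$.

By Lemma \ref{lem:stabilizers}, we can apply Proposition \ref{prop:thickening} to this bundle with $U=\End(\End\C^n)^{\oplus3}$. This representation has real dimension $6n^4$, and the scalars act trivially on it. We obtain a contractible manifold of dimension
\[ 2\big(6n^4(d+1)+2d+1\big)=24n^8+20n^4+2, \]
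on which the scalars act trivially, with a smooth bundle of type $d$. \qed

\section{Applications to the linearity problem}

\subsection{The examples}

For a prime $p\geq5$, put $h=\lfloor\sqrt p\rfloor$ and
\[ G_p=\big(\SU(p)\times\SU(p)\big)/Z_p,\qquad Z_p=\{(z,z^{-h}) : z\in S^1,\ z^p=1\}. \]
This is a compact connected semisimple group with centre of order $p$.

\begin{thm}\label{thm:examples}
The group $G_p$ acts smoothly and effectively on $\R^N$ for every $N\geq25p^8$, and
\[ \rdim G_p\geq p^{\sqrt p/4}. \]
\end{thm}

\begin{proof}
Choose $k\geq1$ with $k\equiv h\pmod p$ and $k\equiv1\pmod{(p-1)!}$. Let $M$ and $\cV$ be given by Theorem \ref{thm:adams} with $n=p$. The group $\SU(p)\times\SU(p)$ acts on the total space of $\cV\otimes\C^p$, the first factor through $M$ and $\cV$, the second through $\C^p$.

A central element $(z,w)$ acts on the fibres by the scalar $z^kw$. So the kernel of the action meets the centre in $Z_p$. In particular it contains neither factor. Being a closed normal subgroup, it is central, and hence equal to $Z_p$.

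The total space is diffeomorphic to $M\times\R^{4p^6}$. This manifold is contractible and simply connected at infinity, so it is diffeomorphic to a Euclidean space by Stallings' theorem \cite{St}. Its dimension is $24p^8+4p^6+20p^4+2\leq25p^8$. Multiplying by a trivial representation gives all larger dimensions.

A faithful representation of $G_p$ has an irreducible constituent $\pi\boxtimes\pi'$ on which the centre acts nontrivially. Let $z\mapsto z^i$ and $w\mapsto w^j$ be the central characters of $\pi$ and $\pi'$. Then $i\equiv hj$ and $j\not\equiv0$ modulo $p$. Write $\|j\|$ for the distance from $j$ to $p\Z$. If $\|j\|<\sqrt p/2$, then $h\|j\|<p/2$, so $\|i\|=h\|j\|\geq h\geq\sqrt p/2$. Thus one of $\|i\|$, $\|j\|$ is at least $m=\lceil\sqrt p/2\rceil$.

An irreducible representation of $\SU(p)$ with central character $z\mapsto z^i$, $0<i<p$, has among its weights all the $\binom pi$ weights of the minuscule representation $\Lambda^i\C^p$ \cite[Ch.\ VIII, \S7]{Bo}. Since $m\leq\sqrt p$, we get
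\[ \dim(\pi\boxtimes\pi')\geq\binom pm\geq\Big(\frac pm\Big)^m\geq p^{\sqrt p/4}.\qedhere \]
\end{proof}

\begin{cor}\label{cor:lower}
For every sufficiently large $N$, some $G_p$ acts smoothly and effectively on $\R^N$ and satisfies $\rdim G_p>\exp(N^{1/16})$. In particular this group is not isomorphic to a closed subgroup of $\mathrm O(N)$.
\end{cor}

\begin{proof}
By Bertrand's postulate there is a prime $p$ with $25p^8\leq N\leq25(2p)^8$. Then $\sqrt p\geq N^{1/16}/2$. So $\log\rdim G_p\geq N^{1/16}(\log p)/8$, which exceeds $N^{1/16}$ once $p>e^8$.
\end{proof}

\begin{rem}\label{rem:discs}
The complexes $Y_n$ are infinite, and this cannot be avoided with our isotropy groups. For example, the tetrahedral subgroup of $\mathrm{PU}(2)$ is an extension of a cyclic group by a $2$-group. By Smith theory and the Lefschetz formula it has a fixed point on every finite contractible complex, whereas it has none on $Y_2$. Smooth actions on discs would therefore require bundles over additional isotropy groups, which we have not constructed.
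\end{rem}

\subsection{An upper bound}

The following elementary estimate completes the proof of Theorem \ref{thm:main}.

\begin{prop}\label{prop:upper}
If a compact connected Lie group $G$ acts smoothly and effectively on $\R^N$, then
\[ \rdim G\leq\frac N2\,2^{N/2}+N^2. \]
\end{prop}

\begin{proof}
Let $r$ be the rank of $G$. By Smith theory, the subgroup $(\Z/3)^r$ of a maximal torus has a fixed point. It acts faithfully on the tangent space there, so $2r\leq N$.

The centre of $G$ lies in a maximal torus, so its character group is generated by $r$ elements. Each of these is the central character of an irreducible representation whose restriction to each simple factor is a multiple of a trivial or minuscule representation. A minuscule representation of a simple group of rank $s$ has dimension at most $2^s$, by the list in \cite[Ch.\ VIII, \S7]{Bo}. So each of these $r$ representations has dimension at most $2^r$.

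Their sum is faithful on the centre. Adding the complexified adjoint representation, which has dimension at most $4r^2$, gives a faithful representation of $G$.
\end{proof}

\end{document}
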